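\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newcommand{\BF}{\mathbb{F}}
\newcommand{\BP}{\mathbb{P}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CM}{\mathcal{M}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\ov}[1]{\overline{#1}}
\newcommand{\wt}[1]{\widetilde{#1}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\N}{N}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
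\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Norm Surjectivity over Finitely Generated Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X\subset\BP^n$ be a hypersurface of degree at most $n$ over a finitely generated field $F$ of characteristic $0$. For which $q$ do the norms from the closed points of $X$ generate the Milnor $K$-group $K_q(F)$? We prove that they do as soon as $F$ has cohomological dimension at most $q+1$, as conjectured by Kato and Kuzumaki.

The proof removes the entries of a symbol one at a time by working on Berkovich curves, and passes from local to global by means of Jannsen's cohomological Hasse principle.
\end{abstract}

\maketitle

\section{Introduction}
In \cite{KK}, Kato and Kuzumaki propose a Diophantine description of cohomological dimension. For a scheme $X$ of finite type over a field $F$, let $N_q(X/F)$ be the subgroup of the Milnor $K$-group $K_q(F)$ generated by the norms from the residue fields of the closed points of $X$. The field $F$ is called $C_i^q$ if $N_q(X/F')=K_q(F')$ for every finite extension $F'/F$ and every hypersurface $X\subset\BP^n_{F'}$ of degree $e$ with $e^i\leq n$. They conjecture that a perfect field is $C_i^q$ if and only if $\cd F\leq i+q$. This fails for certain fields constructed for the purpose \cite{CTM}, but it has remained open for the fields of arithmetic. In the Fano range $i=1$, Wittenberg proves:

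\begin{theorem}\cite[Corollaire 5.5, Th\'eor\`eme 6.1]{Wit}\label{thm:wit}
 Totally imaginary number fields and $p$-adic fields are $C_1^1$.
\end{theorem}

Building on \cite{ELW}, he calls $F$ \emph{strongly $C_1^q$} if $\chi(X,\CE)$ annihilates $K_q(F')/N_q(X/F')$ for every finite extension $F'/F$, every proper $F'$-scheme $X$ and every coherent sheaf $\CE$ on $X$. This implies $C_1^q$, since $\chi(X,\CO_X)=1$ for a hypersurface of degree at most $n$ in $\BP^n$.

In this paper, we settle the case $i=1$ of the conjecture for all finitely generated fields of characteristic $0$.

\begin{theorem}\label{thm:main}
 Let $F$ be a finitely generated field of transcendence degree $d$ over $\BQ$ and let $q\geq0$. Then the following are equivalent:
 \begin{enumerate}[(i)]
  \item $F$ is $C_1^q$.
  \item $F$ is strongly $C_1^q$.
  \item $\cd F\leq q+1$, that is, $F$ is not formally real and $q\geq d+1$.
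 \end{enumerate}
\end{theorem}

The local part of the argument also gives:

\begin{theorem}\label{thm:local}
 A function field in $d$ variables over a $p$-adic field is strongly $C_1^{d+1}$.
\end{theorem}

Theorem~\ref{thm:main} applies to many varieties other than hypersurfaces, see Example~\ref{ex:final}. For $d>0$ it was open already in the simplest case: Gambardella and Shaw \cite[\S6.3]{GSh} point out that no property $C_i^q$ with $i>0$ was known for $k(t)$ with $k$ a totally imaginary number field. For function fields of $p$-adic curves, Izquierdo and Lucchini Arteche \cite{ILA2} prove $C_2^2$ and leave $C_1^2$ open in general; see \cite{Gam} for curves over higher local fields. They also prove the analogue of the conjecture with homogeneous spaces in place of hypersurfaces \cite{ILA1}. That $\BQ_p$ is strongly $C_1^1$ is a recent theorem of Gambardella and Kartas \cite{GK}.

The strategy is as follows. We single out a class $\CA_0$ of fields over which the index of a variety divides its Euler characteristics. We then forget the variety and show that $K_{d+1}(F)/\ell$ is generated by the norms from \emph{any} set of finite extensions which has a member inside each algebraic extension of $F$ in $\CA_0$. In this form the local problem admits an induction on $d$, which reduces it to a statement about $K_1$ of curves. The global obstruction lives on the dual complexes of boundary divisors, and we remove it cone by cone.

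Several ingredients come from earlier work. Gambardella and Kartas \cite{GK} realise symbols as norms from towers of radical extensions over which the variety becomes soluble, and we use their transfer theorem together with a theorem of Jahnke and Kartas \cite{JK}. Killing a local-global obstruction by linearly disjoint extensions is the idea behind Izquierdo's proof of Theorem~\ref{thm:wit} for number fields \cite{Izq}, which rests on \cite{DW}. The global input is due to Jannsen \cite{Jan}.

\subsection{Notation and conventions}
We fix a prime $\ell$ and put $k_q(F)=K_q(F)/\ell$. In characteristic different from $\ell$, we identify $k_q(F)$ with $H^q(F,\mu_\ell^{\otimes q})$ by the norm residue theorem of Rost and Voevodsky. We write $G_F$ for the absolute Galois group of $F$, and PAC for pseudo-algebraically closed.

A field is \emph{$\ell$-special} if it is perfect and its absolute Galois group is pro-$\ell$. A \emph{hull} of $F$ is the perfect closure of the fixed field of an $\ell$-Sylow subgroup of $G_F$.

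Valuations have rank $1$ unless we say otherwise. A valued field $K$ has valuation ring $\CO_K$, value group $\Gamma_K$ and residue field $\wt K$. We put $r(K)=\dim_{\BF_\ell}\Gamma_K/\ell\Gamma_K$. This number does not increase in algebraic extensions. If $K$ is henselian of residue characteristic different from $\ell$, then passing to a hull preserves $r(K)$ and replaces $\wt K$ by a hull. A perfect henselian field is existentially closed in its completion, by generic smoothness and the implicit function theorem.

\section{Preliminary definitions}
In this section, fields have characteristic different from $\ell$, and $\CC$, $\CC'$ are classes of $\ell$-special fields.

\begin{definition}
 A set $\CF$ of finite extensions of $F$ is \emph{$\CC$-covering} if every algebraic extension of $F$ which belongs to $\CC$ contains an $F$-isomorphic copy of a member of $\CF$. An element of $k_q(F)$ is \emph{$\CC$-normic} if it lies in $\sum_{W\in\CF}\N_{W/F}k_q(W)$ for every $\CC$-covering $\CF$. We call $k_q(F)$ $\CC$-normic if all its elements are.
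\end{definition}

Replacing each $W$ by its maximal separable subextension does not change the sum, so we may assume that the members of $\CF$ are separable. The $\CC$-normic elements form an ideal of $k_*(F)$ by the projection formula. This ideal contains $1$ if a hull of $F$ belongs to $\CC$.

\begin{definition}
 Let $\xi:k_q(F)\to\BF_\ell$ be a character. For a finite extension $W/F$, put $\xi_W=\xi\circ\N_{W/F}$. We say that $\xi$ \emph{survives} in an algebraic extension $M/F$ if $\xi_W\neq0$ for all finite subextensions $W$ of $M$.
\end{definition}

If $\xi$ survives in $M$, then it survives in a hull of $M$, because norms of degree prime to $\ell$ are surjective on $k_q$.

\begin{lemma}\label{lem:survive}
 The group $k_q(F)$ is $\CC$-normic if and only if each of its non-zero characters survives in a field belonging to $\CC$.
\end{lemma}
\begin{proof}
 A character $\xi$ survives in no field of $\CC$ if and only if the set of those $W$ with $\xi_W=0$ is $\CC$-covering.
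\end{proof}

The next lemma drives all our inductions.

\begin{lemma}\label{lem:product}
 Let $F/E$ be a field extension, $\alpha\in k_a(E)$ and $\beta\in k_b(F)$. Assume that $\alpha$ is $\CC$-normic, and that $\beta$ becomes $\CC'$-normic in every compositum $FM$ with $M\in\CC$ algebraic over $E$. Then $\alpha\beta\in k_{a+b}(F)$ is $\CC'$-normic.
\end{lemma}
\begin{proof}
 Let $\CF$ be a $\CC'$-covering of $F$. Call a finite extension $F'/F$ \emph{suitable} if $\beta_{F'}$ is a sum of norms from extensions of $F'$ which contain a member of $\CF$. By the base change formula for norms \cite[\S7.3]{GSz}, finite extensions of suitable fields are suitable.

 Let $M\in\CC$ be algebraic over $E$. For any compositum $FM$, the composita of $FM$ with the members of $\CF$ form a $\CC'$-covering of $FM$. So $\beta_{FM}$ is a sum of norms from them, and this relation descends to a suitable subfield of $FM$. Now $\Spec(F\otimes_EM)$ is the inverse limit of the finite sets $\Spec(F\otimes_EE')$ with $E'\subset M$ finite over $E$. Hence for some such $E'$, all residue fields of $F\otimes_EE'$ are suitable.

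 The fields $E'$ with this property therefore form a $\CC$-covering of $E$, and $\alpha$ is a sum of norms from them. By base change, $\alpha_F$ is a sum of norms from suitable fields. We conclude by the projection formula.
\end{proof}

\begin{lemma}\label{lem:kummer}
 Let $\xi$ be a character of $k_1(F)$ with $\xi(u)\neq0$. There is a sequence $(w_m)$ with $w_0=(-1)^{\ell-1}u$ and $w_{m+1}^\ell=w_m$ such that $\xi$ survives in $F(w_1,w_2,\dots)$.
\end{lemma}
\begin{proof}
 For $m\geq1$, the norm of $T$ in $F[T]/(T^{\ell^m}-w_0)$ is $u$. So $\xi$ survives in one of the factors of this algebra. Apply K\"onig's lemma.
\end{proof}

\section{Admissible fields}
For a henselian field $L$ of characteristic $0$ and residue characteristic $\ell$, put
\[\Omega(L)=\Omega^1_{\CO_{\ov L}/\CO_L}.\]
This is a torsion module, and it surjects onto $\Omega(M)$ for $M/L$ algebraic. Fix compatible primitive $\ell^m$-th roots of unity $\zeta_m$ and put $\omega_m=d\zeta_m/\zeta_m$, so that $\ell\omega_{m+1}=\omega_m$.

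\begin{definition}\label{def:adm}
 Among countable $\ell$-special fields of characteristic different from $\ell$, consider the following closure condition on a class:
 \begin{enumerate}
  \item[(H)] a henselian field $L$ with $r(L)=0$ belongs to the class if $\wt L$ does.
 \end{enumerate}
 The class $\CA_0$ of \emph{admissible fields of level $0$} is the smallest class satisfying (H) which contains
 \begin{enumerate}
  \item[(a)] the PAC fields,
  \item[(b)] the henselian fields $L$ of residue characteristic $\ell$ with $\Omega(L)=0$.
 \end{enumerate}
 The class $\CA_1$ of \emph{admissible fields of level $1$} is the smallest class satisfying (H) which contains
 \begin{enumerate}
  \item[(c)] the fields of transcendence degree at most $1$ over a field in $\CA_0$,
  \item[(d)] the henselian fields $L$ with $r(L)=1$ and $\wt L\in\CA_0$,
  \item[(e)] the henselian fields $L$ of residue characteristic $\ell$ for which the $\omega_m$ generate $\Omega(L)$.
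 \end{enumerate}
\end{definition}

We have $\CA_0\subset\CA_1$, and both classes are closed under algebraic extensions. For (a) this is \cite[Corollary 11.2.5]{FJ}, and the other cases follow from the remarks above. We shall argue by induction on the number of applications of (H) needed to reach a given field.

\begin{example}\label{ex:padic}
 Let $K$ be a countable subfield of a $p$-adic field $k$ which is algebraically closed in $k$, for instance the henselisation $\BQ_{(p)}$ of $\BQ$ at $p$. Then a hull of $K$ belongs to $\CA_1$. If $\ell\neq p$, it is of type (d), since infinite algebraic extensions of finite fields are PAC by the Lang--Weil estimates. If $\ell=p$, it is of type (e), since $\Omega(K)=\Omega(k)$ is generated by the $\omega_m$ by Fontaine's theorem \cite[Th\'eor\`eme 1]{Fon}.
\end{example}

\subsection{In level \texorpdfstring{$0$}{0}}
We use two results on valuations of arbitrary rank. First, let $K$ be a henselian field all of whose finite extensions are unramified, in other words a tame field with divisible value group. If its residue field is strongly $C_1^0$, then so is $K$ \cite[Theorem C]{GK}. Secondly, an ultrapower of a perfectoid field of residue characteristic $\ell$, along a non-principal ultrafilter on $\mathbb N$, carries a henselian valuation of residue characteristic $\ell$ for which all finite extensions are unramified \cite[\S1.4, Theorem, part (I)]{JK}.

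\begin{proposition}\label{prop:index}
 Every $L\in\CA_0$ is strongly $C_1^0$. In particular, if $\CE$ is a coherent sheaf on a non-empty proper $L$-scheme $X$, then $X$ has a closed point of degree dividing $\chi(X,\CE)$.
\end{proposition}
\begin{proof}
 Over an $\ell$-special field, the index of $X$ is the least degree of a closed point. So the first assertion implies the second.

 Let $L$ be of type (a). The Grothendieck group of coherent sheaves on $X$ is generated by the direct images of the sheaves $\CO_Y$, where $Y$ is normal, integral and finite over $X$. Such a $Y$ is geometrically integral over $L'=H^0(Y,\CO_Y)$, so it has an $L'$-point, and $[L':L]$ divides $\chi(Y,\CO_Y)$.

 In (H), all finite extensions of $L$ are unramified, and the first quoted result applies.

 Next, an $\ell$-special field of characteristic $\ell$ is strongly $C_1^0$, by a standard use of Frobenius. Indeed, let $Y$ be integral and proper of dimension $i>0$. The direct image of $\CO_Y$ under the absolute Frobenius has rank $\ell^i$ and the same Euler characteristic as $\CO_Y$. Thus $(\ell^i-1)\chi(Y,\CO_Y)$ is an integral combination of Euler characteristics of sheaves with smaller support. As the index is a power of $\ell$, we conclude by induction on $i$.

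 Finally, let $L$ be of type (b). Its valuation is not discrete, and its completion is perfectoid by \cite[Proposition 6.6.6]{GR}. An ultrapower $L^*$ of the completion is $\ell$-special, and it is strongly $C_1^0$ by the two quoted results and the previous paragraph. Since $L$ is existentially closed in $L^*$, the least degree of a closed point is the same for $X$ and $X_{L^*}$.
\end{proof}

\subsection{In level \texorpdfstring{$1$}{1}}

\begin{lemma}\label{lem:tame}
 Let $K$ be a countable henselian field of residue characteristic different from $\ell$ and let $n\in\{0,1\}$. Then $k_1(K)$ is $\CA_n$-normic in each of the following cases:
 \begin{enumerate}[(i)]
  \item $r(K)=1$ and a hull of $\wt K$ belongs to $\CA_n$;
  \item $r(K)=0$ and $k_1(\wt K)$ is $\CA_n$-normic.
 \end{enumerate}
\end{lemma}
\begin{proof}
 Let $\xi$ be a non-zero character of $k_1(K)$. In case (i), the elements with valuation outside $\ell\Gamma_K$ generate $K^\times$, so $\xi(u)\neq0$ for one of them. The tower of Lemma~\ref{lem:kummer} has $\ell$-divisible value group and residue field $\wt K$. Its hull belongs to $\CA_n$ by (H).

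 In case (ii), we have $k_1(K')=k_1(\wt{K'})$ for all finite unramified $K'/K$, compatibly with norms. As a character of $k_1(\wt K)$, $\xi$ survives in some $M\in\CA_n$. It then survives in the unramified extension of $K$ which lifts the separable part of $M$. A hull of this extension has residue field $M$ and belongs to $\CA_n$ by (H).
\end{proof}

\begin{lemma}\label{lem:wild}
 If $L$ is of type (e), then $k_1(L)$ is $\CA_0$-normic.
\end{lemma}
\begin{proof}
 Let $\xi$ be a non-zero character of $k_1(L)$. Suppose first that $\ell=2$ and that $-u$ is a square whenever $\xi(u)\neq0$. Then $k_1(L)$ has order $2$. As $L$ is not formally real, $G_L\cong\BZ_2$. So all norms are surjective and $\xi$ survives in $\ov L\in\CA_0$.

 In all other cases we can choose $u\in\CO_L$ with $\xi(u)\neq0$ such that neither $u$ nor $-u$ is an $\ell$-th power. With $w_0=(-1)^{\ell-1}u$, all polynomials $T^{\ell^m}-w_0$ are then irreducible. Take $(w_m)$ as in Lemma~\ref{lem:kummer}. The sequences $(w_m)$ and $(\zeta_mw_m)$ generate conjugate fields $M$ and $M'$, and $\xi$ survives in both.

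 Let $P,P'\subset\Omega(L)$ be the submodules generated by the $dw_m$ and by the $d(\zeta_mw_m)$ respectively. From
 \[d(\zeta_mw_m)-\zeta_m\,dw_m=\zeta_mw_m\omega_m\]
 we get $P+P'\supset w_0\Omega(L)=\Omega(L)$, the equality holding because $\Omega(L)$ is $\ell$-divisible. As $\Omega(L)$ is an increasing union of cyclic modules over a valuation ring, its submodules are totally ordered. Hence $P$ or $P'$ is all of $\Omega(L)$. So $\Omega(M)=0$ or $\Omega(M')=0$, and $\xi$ survives in a field of type (b).
\end{proof}

The following lemma produces new fields of types (b) and (e).

\begin{lemma}\label{lem:unbounded}
 Let $L$ be of type (b) or (e), and let $M/L$ be a henselian valued extension of transcendence degree $1$. If $\{dz:z\in\CO_M\}$ is an unbounded subset of the line $\Omega^1_{M/L}$, then a hull of $M$ has the same type as $L$.
\end{lemma}
\begin{proof}
 It suffices to show that the image of $\Omega(L)$ generates $\Omega(M)$. The quotient of $\Omega(M)$ by the submodule it generates equals the quotient of $\Omega^1_{\CO_{\ov M}/\CO_{\ov L}}$ by the $dz$ with $z\in\CO_M$. Since $\ov L$ is algebraically closed, $\Omega^1_{\CO_{\ov M}/\CO_{\ov L}}$ is torsion-free \cite[Theorem 6.5.20]{GR}. So it embeds in the line $\Omega^1_{\ov M/\ov L}$, which is generated over $\CO_{\ov M}$ by any unbounded subset.
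\end{proof}

\section{\v Cech complexes}
Let $A$ be an additive covariant functor from finite \'etale $F$-schemes to $\BF_\ell$-vector spaces. For a finite \'etale $F$-scheme $Z$, we write $A(Z^{\bullet+1})$ for the complex with $A(Z^{b+1})$ in degree $b\geq0$, whose differential is the alternating sum of the projections. For a set $\CF$ of finite separable extensions of $F$, put
\[H_b(\CF,A)=\varinjlim_ZH_b(A(Z^{\bullet+1})),\]
where $Z$ runs through the disjoint unions of the spectra of finitely many members of $\CF$.

\begin{lemma}\label{lem:homotopy}
 Let $b\geq1$. If a cycle in $A(Z^{b+1})$ is the image of a cycle of the complex $A(W\times Z^{\bullet+1})$, then it becomes a boundary in $A((Z\sqcup W)^{\bullet+1})$.
\end{lemma}
\begin{proof}
 It is the boundary of the image of the lifted cycle under the inclusion $W\times Z^{b+1}\subset(Z\sqcup W)^{b+2}$.
\end{proof}

Now assume that $F$ has characteristic different from $\ell$ and that $\cd_\ell F\leq q+1$. Let $(F_v)$ be a family of separable algebraic extensions of $F$. Corestriction makes
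\[T(Y)=H^{q+1}(Y,\mu_\ell^{\otimes q}),\qquad T_v(Y)=H^{q+1}(Y_{F_v},\mu_\ell^{\otimes q})\]
into covariant functors of $Y$.

\begin{proposition}\label{prop:criterion}
 Assume that all $k_q(F_v)$ are $\CA_0$-normic, that restriction gives an exact sequence of functors
 \begin{equation}\label{eq:hasse}
  0\to T\to\bigoplus_vT_v\to A\to0,
 \end{equation}
 and that $H_2(\CF,A)=0$ for every $\CA_0$-covering $\CF$. Then $k_q(F)$ is $\CA_0$-normic.
\end{proposition}
\begin{proof}
 For non-empty $Z$, the permutation modules $P_b=\BF_\ell[Z(\ov F)^{b+1}]$ form a resolution of $\BF_\ell$. Put $M=\ker(P_0\to\BF_\ell)=\operatorname{coker}(P_2\to P_1)$. By Shapiro's lemma and the long exact sequence,
 \[k_q(F)/\N k_q(Z)=\ker\bigl(H^{q+1}(F,M\otimes\mu_\ell^{\otimes q})\to T(Z)\bigr).\]
 Since $H^{q+1}(F,-)$ is right exact, this group is $H_1(T(Z^{\bullet+1}))$. So we must show that $H_1(\CF,T)=0$ for every $\CA_0$-covering $\CF$. The same computation over $F_v$ gives $H_1(\CF,T_v)=0$. We conclude by the homology sequence of \eqref{eq:hasse}.
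\end{proof}

\section{Function fields over admissible fields}

\subsection{In dimension \texorpdfstring{$1$}{1}}

\begin{theorem}\label{thm:curve}
 Let $n\in\{0,1\}$ and let $F$ have transcendence degree $1$ over $L\in\CA_n$. Then $k_1(F)$ is $\CA_n$-normic.
\end{theorem}

The proof occupies this subsection. We treat $n=0$ before $n=1$, each by induction on the construction of $L$.

It is enough to consider $F=L(t)$. Indeed, $F^\times$ is generated by elements $u$ which are transcendental over $L$, and we can apply Lemma~\ref{lem:product} with $E=L(u)$, $\alpha=u$ and $\beta=1$. The same lemma settles type (c). If $L$ has transcendence degree at most $1$ over $L_0\in\CA_0$, take $E=L_0(u)$, $\CC=\CA_0$ and $\CC'=\CA_1$; the hulls of the composita $FM$ are again of type (c).

From now on $F=L(t)$.

\begin{proof}[Proof of Theorem~\ref{thm:curve} for type (a)]
 We apply Proposition~\ref{prop:criterion} with $q=1$ to the henselisations $F_v$ at the closed points of $\BP^1_L$. The groups $k_1(F_v)$ are $\CA_0$-normic by Lemma~\ref{lem:tame}(i).

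 Let $C$ be a smooth, projective, geometrically connected curve over a finite extension $L'$ of $L$. As $L'$ is perfect and PAC, it has cohomological dimension at most $1$, the group $H^1(L',\Pic\ov C)$ vanishes and $H^2(L',\Pic\ov C)=H^1(L',\BQ/\BZ)$. Tsen's theorem and the divisor sequence give the exact sequence
 \[0\to\Br L'(C)\to\bigoplus_{y}H^1(L'(y),\BQ/\BZ)\to H^1(L',\BQ/\BZ)\to0,\]
 where $y$ runs through the closed points of $C$ (cf.\ \cite{Efr}). It stays exact on $\ell$-torsion because $\Br L'(C)$ is $\ell$-divisible. This yields \eqref{eq:hasse} with $A(Y)=H^1(L_Y,\BZ/\ell)$, where $L_Y$ is the integral closure of $L$ in $\CO(Y)$.

 Let $\CF$ be an $\CA_0$-covering and let $Z$ be split by a finite Galois extension $N/F$. We claim that $F$ has a separable algebraic PAC extension $M$ which is linearly disjoint from $N\ov L$. Let $E/F$ be finite, separable and linearly disjoint from $N\ov L$, and let $f\in E[x,y]$ be absolutely irreducible and separable in $y$. The set of $a\in\ov L(t)$ for which $f(a,y)$ is separable and irreducible over $EN\ov L$ contains a separable Hilbert subset of $\ov L(t)$. So it contains $a_0+a_1t$ for all $(a_0,a_1)$ in a dense open subset of the plane \cite[Corollary 12.2.3, Proposition 13.2.1]{FJ}, and hence it meets $F$. Adjoining to $E$ a root of $f(a,y)$ for such an $a\in F$ preserves the linear disjointness. Countably many such steps produce $M$.

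 A hull of $M$ contains some $W\in\CF$, and $W_0=W\cap N\ov L$ has degree prime to $\ell$ over $F$. The schemes $W\times Z^{b+1}$ and $W_0\times Z^{b+1}$ have the same constants. So in
 \[A(W\times Z^{\bullet+1})\to A(W_0\times Z^{\bullet+1})\to A(Z^{\bullet+1})\]
 the first map is an isomorphism. The second is split by restriction divided by $[W_0:F]$. By Lemma~\ref{lem:homotopy}, $H_2(\CF,A)=0$.
\end{proof}

In the remaining cases $L$ is henselian. By Lemma~\ref{lem:survive}, we may fix a non-zero character $\xi$ of $k_1(F)$ \emph{which survives in no field of $\CA_n$} and look for a contradiction.

A finite separable extension $E/F$ is the function field of a smooth projective $L$-curve $C_E$. Let $C_E^\an$ be its Berkovich analytification over the completion $\widehat L$. We call $x\in C_E^\an$ \emph{algebraic} if it lies over a closed point of $C_E$, and then write $E_x$ for the henselisation of $E$ at that closed point. The other points $x$ are the valuations of $E$ extending that of $L$, and $E_x$ again denotes the henselisation. We call $E$ \emph{live} if $\xi_E\neq0$, and put
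\[B_E=\{x\in C_E^\an:\xi\text{ survives in }E_x\}.\]
For $E\subset E'$, the set $B_{E'}$ maps into $B_E$. The next lemma is a local-global principle in the spirit of \cite{HHK}.

\begin{lemma}\label{lem:support}
 The set $B_E$ is compact. If $E$ is live, it is non-empty.
\end{lemma}
\begin{proof}
 Let $x\notin B_E$, and choose a finite extension $E\subset W\subset E_x$ with $\xi_W=0$. The map $C_W^\an\to C_E^\an$ is \'etale with trivial extension of completed residue fields at a point over $x$. So it has a section on a neighbourhood of $x$ \cite[Theorem 3.4.1]{Ber93}. For $x'$ in this neighbourhood, $W$ embeds in the completion of $E_{x'}$ and hence in $E_{x'}$. Thus $B_E$ is closed.

 Suppose that $B_E$ is empty. By compactness there is a finite disjoint union $D$ of curves $C_W$ with $\xi_W=0$ such that $f:D^\an\to C_E^\an$ has local sections everywhere. Let $g:D'\to C_E$ be the normalisation of $D\times_{C_E}D$, and write $\CM^\times$ for the sheaves of invertible meromorphic functions. The sequence
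 \[g_*\CM^\times\xrightarrow{\N_1/\N_2}f_*\CM^\times\xrightarrow{\ \N\ }\CM^\times\to1\]
 on the topological space $C_E^\an$ is exact, as a local section provides a contracting homotopy.

 On the analytification of a smooth projective curve we have $H^1(\CM^\times)=0$. Indeed, the sheaf of divisors is a direct sum of skyscraper sheaves, and by GAGA every line bundle has an invertible meromorphic section. Moreover $g_*$ is exact and $C_E^\an$ has dimension $1$. So $H^1$ of the kernel of $\N$ vanishes, and $\N$ is surjective on global sections. Global meromorphic functions are rational (see \cite[Chapter 3]{Ber90} for these facts). Thus every $u\in E^\times$ is the norm of a rational function on $D_{\widehat L}$, and hence of one on $D$, since $L$ is existentially closed in $\widehat L$. So $\xi_E=0$.
\end{proof}

Consequently, for a tower $E_0\subset E_1\subset\cdots$ of live fields there are compatible points $x_m\in B_{E_m}$, and $\xi$ survives in $\bigcup_m(E_m)_{x_m}$. If every $B_{E_m}$ has a point over a given compact set $K\subset\BP^{1,\an}$, we can choose the $x_m$ over $K$.

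We call a compact set $K\subset\BP^{1,\an}$ \emph{removable} if every live $E$ has a live extension $E'$ such that $B_{E'}$ has no point over $K$.

\begin{lemma}\label{lem:remove}
 Let $x\in\BP^{1,\an}$. Assume that $k_1(E_y)$ is $\CA_n$-normic for all $E$ and all $y\in C_E^\an$ over $x$. Then $\{x\}$ is removable. In particular, algebraic points are removable.
\end{lemma}
\begin{proof}
 Choose $u$ with $\xi_E(u)\neq0$, and let $y$ lie over $x$. The finite separable extensions of $E_y$ in which $\xi$ does not survive form an $\CA_n$-covering. The quotient of $E_y^\times$ by their norms is therefore $\ell$-divisible, and it has finite exponent. After raising $u$ to a power prime to $\ell$, we find for each $y$ over $x$ a finite product $R_y$ of such extensions and an element $g_y\in R_y^\times$ of norm $u$.

 By repeating factors, we may assume that all $R_y$ have the same degree $e\geq2$. Rational points are Zariski dense in the norm one torus of $R_y$, so we may also assume that $g_y$ generates $R_y$. Its characteristic polynomial is then separable with constant term $(-1)^eu$. By weak approximation and Krasner's lemma, there is a monic $P\in E[T]$ with the same constant term such that $E_y[T]/(P)\cong R_y$ for all $y$ over $x$. The norm of $T$ in $E[T]/(P)$ is $u$, so one of the factors $E'$ of this algebra is live. Its henselisations over $x$ are factors of the $R_y$, as required.

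 For algebraic $x$, the assumption holds by Lemma~\ref{lem:tame}(i).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:curve} for types (b) and (e)]
 For an integer $c\geq1$, the set
 \[K_c=\{x\in\mathbb A^{1,\an}:|t(x)|\leq c\text{ and }|Q'(x)|\leq c|Q(x)|\text{ for all }Q\in L[t]\}\]
 is compact and contains no algebraic point. We claim that it is removable.

 Let $E$ be live, choose $u\in E$ transcendental over $L$ with $\xi_E(u)\neq0$, and let $E_m=E(w_m)$ be given by Lemma~\ref{lem:kummer}. If every $B_{E_m}$ had a point over $K_c$, then $\xi$ would survive in a henselian valued extension $M$ of $L$ containing all $w_m$. Let $z_m=w_m^{\pm1}$, with the sign chosen so that $z_m\in\CO_M$. Then
 \[dz_m=\ell^{-m}z_m\frac{dz_0}{z_0},\qquad|z_m|\geq|z_0|,\]
 so the $dz_m$ are unbounded. By Lemma~\ref{lem:unbounded}, a hull of $M$ belongs to $\CA_n$, contrary to the choice of $\xi$. This proves the claim.

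 There are only countably many algebraic points. So we can build a tower of live fields which removes, one after another, all algebraic points and all $K_c$. By Lemma~\ref{lem:support}, there is then a point $x\in B_F$ which is not algebraic and lies in no $K_c$. The numbers $|Q'(x)/Q(x)|$ with $0\neq Q\in L[t]$ are unbounded. After scaling each $Q$ by a constant so that $|\ell|\leq|Q(x)|\leq1$, we see that Lemma~\ref{lem:unbounded} applies to $F_x$. Since $\xi$ survives in $F_x$, this is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:curve} for type (d) and for (H)]
 Let $x\in\BP^{1,\an}$ be a valuation whose residue field is transcendental over $\wt L$. There are only countably many such points, since each extends the Gauss valuation of $L(g)$ for some $g\in F$. For $y$ over $x$, the group $\Gamma_L$ has finite index in $\Gamma_{E_y}$, and the residue field of $E_y$ has transcendence degree $1$ over $\wt L$. So $k_1(E_y)$ is $\CA_n$-normic: for type (d) by Lemma~\ref{lem:tame}(i) and (c), and for (H) by Lemma~\ref{lem:tame}(ii) and the induction hypothesis for $\wt L$. Hence $x$ is removable.

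 Put $\Delta=\Gamma_L\otimes\BQ\subset\mathbb R$ and write valuations additively. Let $g\in F^\times$ and $j\geq1$. We claim that every live $E$ has a live extension $E'$ such that
 \begin{equation}\label{eq:divisible}
  y(g)\in\ell^j\Gamma_{E'_y}+\Delta\quad\text{for all non-algebraic }y\in C_{E'}^\an.
 \end{equation}
 Choose $u$ with $\xi_E(u)\neq0$ and a non-zero polynomial relation between $g$ and $u$ over $L$. At any $y$, two of its terms have the same valuation. So if $y(g)\notin\Delta$, then $y(u)\equiv s\,y(g)\bmod\Delta$, where $s$ lies in a finite set of rational numbers independent of $y$. After multiplying $u$ by a large power of $g^\ell$, all these $s$ are non-zero. Then $E'=E(w_m)$ from Lemma~\ref{lem:kummer} satisfies \eqref{eq:divisible} for large $m$.

 Build a tower of live fields $E_m$ which removes all algebraic and all residually transcendental points, and which achieves \eqref{eq:divisible} for all $(g,j)$. Choose compatible $x_m\in B_{E_m}$ and put $M=\bigcup_m(E_m)_{x_m}$. This is a henselian valued extension of $L$, and $\wt M$ is algebraic over $\wt L$. The group $\Gamma_M/(\Gamma_M\cap\Delta)$ is torsion-free of rank at most $1$, and it is $\ell$-divisible by \eqref{eq:divisible}. The group $\Gamma_M\cap\Delta$ is torsion over $\Gamma_L$. Hence $r(M)\leq r(L)$, and a hull of $M$ belongs to $\CA_n$ by (d) or (H). Since $\xi$ survives in $M$, this is a contradiction.
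\end{proof}

\subsection{In higher dimensions}

\begin{theorem}\label{thm:higher}
 Let $L$ be a field with a hull in $\CA_n$, and let $F/L$ have transcendence degree at most $d$. Then $k_q(F)$ is $\CA_0$-normic for all $q\geq d+n$.
\end{theorem}
\begin{proof}
 By Lemma~\ref{lem:product} with $E=L$ and $\alpha=1$, we may assume that $L\in\CA_n$. We use induction on $d$.

 If $F/L$ is algebraic, then $F\in\CA_n$ and it suffices to show that $k_n(F)$ is $\CA_0$-normic. This is clear for $n=0$. For $n=1$ it follows by induction on the construction of $F$: use Theorem~\ref{thm:curve} for (c), Lemma~\ref{lem:tame} for (d) and (H), and Lemma~\ref{lem:wild} for (e).

 Otherwise, $k_q(F)$ is generated by products $\{t\}\beta$ with $t$ transcendental over $L$ and $\beta\in k_{q-1}(F)$. By Theorem~\ref{thm:curve}, $\{t\}\in k_1(L(t))$ is $\CA_n$-normic. If $M\in\CA_n$ is algebraic over $L(t)$, then $FM$ has transcendence degree at most $d-1$ over $M$, so $\beta_{FM}$ is $\CA_0$-normic by induction. Lemma~\ref{lem:product} finishes the proof.
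\end{proof}

\section{Finitely generated fields}
Let $F$ be a finitely generated field of transcendence degree $d$ over $\BQ$ which is not formally real, so that $\cd_\ell F=d+2$. We will apply Proposition~\ref{prop:criterion} with $q=d+1$, where $F_v$ runs through the factors of the algebras $F\otimes_\BQ\BQ_{(p)}$ for all primes $p$. By Example~\ref{ex:padic} and Theorem~\ref{thm:higher}, the groups $k_{d+1}(F_v)$ are $\CA_0$-normic.

We use two theorems of Jannsen.
\begin{enumerate}
 \item[(J1)] The sequence \eqref{eq:hasse} is exact, with $A(Y)$ the group of coinvariants
 \[A(Y)=H^d(Y\otimes_\BQ\ov\BQ,\mu_\ell^{\otimes d})_{G_\BQ}\]
 \cite[Theorem 0.1, Proposition 1.2, Remark 1.4(a)]{Jan}. The archimedean place contributes nothing, as a non-real field of transcendence degree $d$ over a real closed field has cohomological dimension at most $d$.
 \item[(J2)] Let $B$ be a connected smooth projective $\BQ$-variety of dimension $e\geq1$. An element of $H^e(\BQ(B)\otimes\ov\BQ,\mu_\ell^{\otimes e})_{G_\BQ}$ is zero if its residues along all prime divisors of $B$ vanish in the corresponding groups of coinvariants \cite[Theorem 0.7]{Jan}.
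\end{enumerate}
It remains to prove that $H_2(\CF,A)=0$. For this we resolve $A$ by combinatorial functors.

\subsection{Cone complexes}
A \emph{pair} for $F$ consists of a smooth projective $\BQ$-variety $B$ with function field $F$ and a simple normal crossings divisor $D\subset B$. A pair $(B',D')$ \emph{dominates} $(B,D)$ if the birational map $B'\to B$ is a morphism which restricts to an open immersion $B'\setminus D'\to B\setminus D$. By resolution of singularities, pairs form a directed set.

A \emph{stratum} is a connected component of an intersection of $j\geq0$ components of $D$. The real valuations of $F$ which are monomial in local equations of these components form a cone $\sigma\cong\mathbb R^j_{\geq0}$. These cones make up a cone complex $\Sigma(B,D)$. If $(B',D')$ dominates $(B,D)$, then a subdivision of $\Sigma(B,D)$ is a subcomplex of $\Sigma(B',D')$; see \cite[\S\S3--5]{JM}. Let $C_\bullet(B,D)$ be the chain complex over $\BF_\ell$ generated in degree $j$ by the oriented $j$-dimensional cones, and let $C_\bullet(F)$ be the direct limit over all pairs. For a finite \'etale $F$-scheme $Y$, we define $C_\bullet(Y)$ as the direct sum over its points.

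For a cone $\sigma$, let $F_\sigma$ be the fraction field of the henselian local ring of $B$ at the generic point of the stratum, and let $\kappa_\sigma$ be its residue field. Let $\pi_\sigma$ be the quotient of $G_{F_\sigma}$ which classifies the covers unramified outside $D$. It is an extension of $G_{\kappa_\sigma}$ by $\widehat\BZ(1)^j$.

Suppose that $Y$ is unramified over $B\setminus D$. By Abhyankar's lemma, the normalisation of $B$ in $Y$ is a toroidal embedding. Its cones over $\sigma$ map bijectively onto $\sigma$ and are indexed by the orbits of $\pi_\sigma$ on $Y(\ov F)$. A toroidal resolution \cite{KKMS} only subdivides these cones, and the resulting pairs are cofinal among the pairs for $Y$. Hence
\begin{equation}\label{eq:cones}
 C_j(Y)=\varinjlim_{(B,D)}\ \bigoplus_{\dim\sigma=j}\BF_\ell[\pi_\sigma\backslash Y(\ov F)],
\end{equation}
and $C_\bullet$ is a complex of covariant functors of $Y$.

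The following lemma recasts Jannsen's results in this language.

\begin{lemma}\label{lem:resolution}
 There is an exact sequence of functors
 \[0\to A\to C_d\to C_{d-1}\to\dots\to C_0\to0.\]
\end{lemma}
\begin{proof}
 The case $d=0$ is trivial. Let $d\geq1$ and let $Y$ be connected. We omit the coefficients and denote base change to $\ov\BQ$ by a bar. For a pair $(B,D)$ for $Y$, put $U=B\setminus D$ and let $D^{[b]}$ be the disjoint union of the strata of codimension $b$. The Leray spectral sequence
 \[E_2^{a,b}=H^a(\ov D{}^{[b]})\Longrightarrow H^{a+b}(\ov U)\]
 has the alternating sums of Gysin maps as its differentials $d_2$. So $E_3^{0,d}=H_d(C_\bullet(\ov B,\ov D))$, and iterated residues give maps
 \begin{equation}\label{eq:residue}
  H^d(\ov U)\to H_d(C_\bullet(\ov B,\ov D))\to H_d(C_\bullet(B,D)).
 \end{equation}

 The coefficient of a $d$-dimensional cone can be computed at any of its valuations $v$ of rational rank $d$: one restricts the class to the inertia groups $I\cong\widehat\BZ(1)^d$ of the extensions of $v$ to $Y\otimes\ov\BQ$, identifies $H^d(I)$ with $\BF_\ell$ by the orientation, and takes the sum. At a valuation of rational rank $d$ outside $\Sigma(B,D)$, the local equations of $D$ have values of rational rank less than $d$, and these restrictions vanish. So the maps \eqref{eq:residue} are compatible with domination and define $\rho:A(Y)\to H_d(C_\bullet(Y))$. Corestriction from an open subgroup of $I$ is the identity on $H^d=\BF_\ell$, so $\rho$ is functorial in $Y$.

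 If the iterated residues of a class vanish in the coinvariants, then so does the class. This follows from (J2), applied to the strata in order of increasing dimension. Hence $\rho$ is injective.

 The pairs with $D=D_0+H$, where $H$ is a general hyperplane section, are cofinal. For such a pair, $C_\bullet(B,D)$ is the mapping cone of
 \begin{equation}\label{eq:bertini}
  C_\bullet(H,D_0\cap H)\to C_\bullet(B,D_0).
 \end{equation}
 By Bertini's theorem, this map is bijective in degrees at most $d-2$ and surjective in degree $d-1$. So $C_\bullet(B,D)$ is exact in degrees less than $d$.

 It remains to see that both maps in \eqref{eq:residue} are surjective for such a pair. The kernel of $C_\bullet(\ov B,\ov D)\to C_\bullet(B,D)$ is spanned by the differences of conjugate cones. The analogue of \eqref{eq:bertini} for these kernels is again bijective in degrees at most $d-2$ and surjective in degree $d-1$. So the kernel is exact in degree $d-1$, and the second map is surjective. For a stratum $S$ of $D_0$ of codimension $b$, the variety $S\setminus H$ is affine. Hence the Gysin map $H^{a-2}(\ov S\cap\ov H)\to H^a(\ov S)$ is surjective for $a+b>d$ and bijective for $a+b>d+1$. It follows that $E_3^{a,b}=0$ for $a+b>d$. Thus $E_\infty^{0,d}=E_3^{0,d}$, and the first map is surjective.
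\end{proof}

\subsection{Acyclicity and proof of main theorem}

\begin{proposition}\label{prop:acyclic}
 Let $\CF$ be an $\CA_0$-covering of $F$. Then $H_b(\CF,C_j)=0$ for all $j$ and all $b\geq1$.
\end{proposition}
\begin{proof}
 Fix $Z$, a pair $(B,D)$ such that $Z$ is unramified outside $D$, and a $j$-dimensional cone $\sigma$. Write $\pi=\pi_\sigma$ and $\kappa=\kappa_\sigma$, and let $G$ be the image of $\pi$ in the permutation group of $Z(\ov F)$. By \eqref{eq:cones}, it suffices to show that the cycles of positive degree in the summand $\BF_\ell[\pi\backslash Z(\ov F)^{\bullet+1}]$ become boundaries after enlarging $Z$.

 \textbf{A subgroup without inertia.} The field $\kappa$ is countable and Hilbertian. So almost every $e$-tuple in $G_\kappa$ freely generates a free profinite group whose fixed field is PAC \cite[Theorems 18.5.6 and 18.6.1]{FJ}. We can therefore lift generators of $G$ to elements of $\pi$ whose images in $G_\kappa$ form such a tuple. The closed subgroup they generate surjects onto $G$ and, by freeness, injects into $G_\kappa$. Let $S$ be one of its $\ell$-Sylow subgroups and let $M_0/F_\sigma$ be the fixed field of $S$.

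 \textbf{Subdividing $\sigma$.} Let $\tau\subset\sigma$ be a $j$-dimensional cone of a dominating pair. Then $F_\sigma\subset F_\tau$, $\kappa_\tau=\kappa$ and $\pi_\tau\cong\pi$. Indeed, a valuation of rational rank $j$ in $\tau$ is monomial for both pairs, so its residue field is both $\kappa_\tau$ and $\kappa$, and its decomposition group maps isomorphically onto both $\pi_\tau$ and $\pi$. Call $\tau$ \emph{good} if the field $F_\tau M_0$ contains a member of $\CF$. This property passes to smaller $j$-dimensional cones.

 We claim that for some dominating pair, all $j$-dimensional cones in $\sigma$ are good. Otherwise, the cones which are not good form an inverse system of non-empty finite sets, and we can choose a compatible family $(\tau)$ of them, indexed by all dominating pairs. The union of the local rings of the corresponding strata is a valuation ring of $F$. It has finite rank, residue field $\kappa$ and henselisation $\bigcup F_\tau$. Every finite extension of $F$ is unramified outside the divisor of some pair, so the absolute Galois group of $\bigcup F_\tau$ is $\varprojlim\pi_\tau=\pi$.

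 Hence $M=\bigcup F_\tau M_0$ is henselian with absolute Galois group $S$. As $S$ injects into $G_\kappa$, the value group of $M$ is divisible, and its residue field is PAC by the choice of $S$. Applying (H) finitely many times gives $M\in\CA_0$. So $M$ contains a member of $\CF$ and some $\tau$ in the family is good, a contradiction.

 \textbf{Lifting cycles.} Passing to a further dominating pair, we obtain for each $j$-dimensional $\tau\subset\sigma$ a member $W\in\CF$, unramified outside the divisor, and a point $w\in W(\ov F)$ fixed by $S\subset\pi_\tau$. Let $G'\subset G$ be the image of the stabiliser of $w$ in $\pi_\tau$. It contains an $\ell$-Sylow subgroup of $G$. The formula
 \[[z]\longmapsto\frac1{[G:G']}\sum_{G'g\in G'\backslash G}[(w,gz)]\]
 defines a section of the map of complexes
 \[\BF_\ell[\pi_\tau\backslash(W(\ov F)\times Z(\ov F)^{\bullet+1})]\to\BF_\ell[\pi_\tau\backslash Z(\ov F)^{\bullet+1}].\]
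 A cycle in the summand of $\sigma$ is a sum of cycles in the summands of the finitely many $\tau$. By Lemma~\ref{lem:homotopy}, it becomes a boundary once the corresponding $W$ are added to $Z$.
\end{proof}

\begin{theorem}\label{thm:global}
 The group $k_q(F)$ is $\CA_0$-normic for all $q\geq d+1$.
\end{theorem}
\begin{proof}
 By Lemma~\ref{lem:resolution}, $H_2(\CF,A)$ has a filtration whose graded pieces are subquotients of the groups $H_{2+d-j}(\CF,C_j)$ with $0\leq j\leq d$. These vanish by Proposition~\ref{prop:acyclic}. So $k_{d+1}(F)$ is $\CA_0$-normic by Proposition~\ref{prop:criterion}. The rest follows because normic elements form an ideal.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
 We have seen that (ii) implies (i).

 Assume (iii), which passes to finite extensions of $F$. Let $\CE$ be a coherent sheaf on a proper $F$-scheme $X$ with $\chi(X,\CE)\neq0$. The group $Q=K_q(F)/N_q(X/F)$ is killed by the degree of any closed point of $X$. Let $\ell$ be a prime and let $\ell^a$ be the exact power of $\ell$ dividing $\chi(X,\CE)$. If $\ell^a$ does not kill the $\ell$-primary part of $Q$, there is a character $\eta:Q\to\BQ/\BZ$ of order $\ell^{a+1}$. Then $\xi=\ell^a\eta$ is a non-zero character of $k_q(F)$.

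 By Theorem~\ref{thm:global}, $\xi$ survives in some $M\in\CA_0$. By Proposition~\ref{prop:index}, $X_M$ has a closed point of degree dividing $\ell^a$, and so does $X_W$ for some finite subextension $W$ of $M$. Therefore $\ell^a\N_{W/F}K_q(W)\subset N_q(X/F)$ and $\xi_W=0$. This contradiction proves (ii).

 Finally, assume that (iii) fails. Then $\cd_2F>q+1$, so some finite extension $F'$ of $F$ has a symbol $\{a,b,c_1,\dots,c_q\}$ which is non-zero modulo $2$. Let $X$ be the conic $ax^2+by^2=z^2$. The symbol $\{a,b\}$ vanishes modulo $2$ at every closed point of $X$, so it annihilates $N_q(X/F')$ modulo $2$. Hence $\{c_1,\dots,c_q\}\notin N_q(X/F')$, and (i) fails.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
 A proper scheme, a coherent sheaf and a symbol are defined over a function field $F_0$ in $d$ variables over a countable subfield $K$ as in Example~\ref{ex:padic}. By Theorem~\ref{thm:higher}, $k_{d+1}(F_0)$ is $\CA_0$-normic for every $\ell$. The preceding proof gives the assertion over $F_0$, and norm groups are compatible with extension of the ground field.
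\end{proof}

\begin{remark}
 Theorem~\ref{thm:main} does not address the properties $C_i^q$ with $i\geq2$ and $q\leq d$. The first of these is $C_2^0$ for totally imaginary number fields. In that range the obstruction used in Proposition~\ref{prop:criterion} no longer lies in the top cohomological degree.
\end{remark}

\begin{example}\label{ex:final}
 Let $F$ be a function field in $d$ variables over a totally imaginary number field or over a $p$-adic field. If $X$ is smooth, projective and rationally connected over $F$, then $\chi(X,\CO_X)=1$, so the norms from the closed points of $X$ generate $K_{d+1}(F)$. The same holds for Enriques surfaces. If $X$ is a smooth projective geometrically connected curve of genus $g$, then $g-1$ annihilates $K_{d+1}(F)/N_{d+1}(X/F)$. In particular, this quotient vanishes for every curve of genus $2$.
\end{example}

\begin{thebibliography}{KKMS73}

\bibitem[Ber90]{Ber90} V.~G. Berkovich, \emph{Spectral theory and analytic geometry over non-Archimedean fields}, Math. Surveys Monogr. 33, Amer. Math. Soc., 1990.

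\bibitem[Ber93]{Ber93} V.~G. Berkovich, \'Etale cohomology for non-Archimedean analytic spaces, \emph{Publ. Math. IH\'ES} 78 (1993).

\bibitem[CTM04]{CTM} J.-L. Colliot-Th\'el\`ene and D.~Madore, Surfaces de del Pezzo sans point rationnel sur un corps de dimension cohomologique un, \emph{J. Inst. Math. Jussieu} 3 (2004).

\bibitem[DW14]{DW} C.~Demarche and D.~Wei, Hasse principle and weak approximation for multinorm equations, \emph{Israel J. Math.} 202 (2014).

\bibitem[Efr01]{Efr} I.~Efrat, A Hasse principle for function fields over PAC fields, \emph{Israel J. Math.} 122 (2001).

\bibitem[ELW15]{ELW} H.~Esnault, M.~Levine and O.~Wittenberg, Index of varieties over Henselian fields and Euler characteristics of coherent sheaves, \emph{J. Algebraic Geom.} 24 (2015).

\bibitem[FJ08]{FJ} M.~D. Fried and M.~Jarden, \emph{Field arithmetic}, third edition, Springer, 2008.

\bibitem[Fon82]{Fon} J.-M. Fontaine, Formes diff\'erentielles et modules de Tate des vari\'et\'es ab\'eliennes sur les corps locaux, \emph{Invent. Math.} 65 (1982).

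\bibitem[Gam25]{Gam} F.~Gambardella, Kato-Kuzumaki's properties for function fields over higher local fields, arXiv:2504.13100.

\bibitem[GK26]{GK} F.~Gambardella and K.~Kartas, Transfer principles and the Kato-Kuzumaki conjecture, arXiv:2603.01815.

\bibitem[GR03]{GR} O.~Gabber and L.~Ramero, \emph{Almost ring theory}, Lecture Notes in Math. 1800, Springer, 2003.

\bibitem[GS17]{GSz} P.~Gille and T.~Szamuely, \emph{Central simple algebras and Galois cohomology}, second edition, Cambridge Univ. Press, 2017.

\bibitem[GS25]{GSh} F.~Gambardella and H.~C. Shaw, Stability of the Kato-Kuzumaki's properties under field extensions, arXiv:2511.05201.

\bibitem[HHK14]{HHK} D.~Harbater, J.~Hartmann and D.~Krashen, Local-global principles for Galois cohomology, \emph{Comment. Math. Helv.} 89 (2014).

\bibitem[ILA22]{ILA1} D.~Izquierdo and G.~Lucchini Arteche, Homogeneous spaces, algebraic $K$-theory and cohomological dimension of fields, \emph{J. Eur. Math. Soc.} 24 (2022).

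\bibitem[ILA24]{ILA2} D.~Izquierdo and G.~Lucchini Arteche, On Kato and Kuzumaki's properties for the Milnor $K_2$ of function fields of $p$-adic curves, \emph{Algebra Number Theory} 18 (2024).

\bibitem[Izq18]{Izq} D.~Izquierdo, On a conjecture of Kato and Kuzumaki, \emph{Algebra Number Theory} 12 (2018).

\bibitem[Jan16]{Jan} U.~Jannsen, Hasse principles for higher-dimensional fields, \emph{Ann. of Math.} 183 (2016). Numbering as in arXiv:0910.2803.

\bibitem[JK23]{JK} F.~Jahnke and K.~Kartas, Beyond the Fontaine-Wintenberger theorem, arXiv:2304.05881.

\bibitem[JM12]{JM} M.~Jonsson and M.~Musta\c t\u a, Valuations and asymptotic invariants for sequences of ideals, \emph{Ann. Inst. Fourier} 62 (2012).

\bibitem[KK86]{KK} K.~Kato and T.~Kuzumaki, The dimension of fields and algebraic $K$-theory, \emph{J. Number Theory} 24 (1986).

\bibitem[KKMS73]{KKMS} G.~Kempf, F.~Knudsen, D.~Mumford and B.~Saint-Donat, \emph{Toroidal embeddings I}, Lecture Notes in Math. 339, Springer, 1973.

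\bibitem[Wit15]{Wit} O.~Wittenberg, Sur une conjecture de Kato et Kuzumaki concernant les hypersurfaces de Fano, \emph{Duke Math. J.} 164 (2015).

\end{thebibliography}

\end{document}
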